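\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\co}{\mathcal O}
\newcommand{\ob}{\overline{\mathcal O}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sW}{\mathsf W}
\newcommand{\bU}{\mathbf U}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lp}{\mathscr L}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Eis}{Eis}

\theoremstyle{plain}
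\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[The $p$-adic inner product formula at nonsplit primes]
{The $p$-adic arithmetic inner product formula at nonsplit primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic Gross-Zagier formula for unitary Shimura varieties of any odd dimension, at ordinary primes $p$ that may be inert or ramified in the CM extension.
It expresses the $p$-adic heights of arithmetic theta lifts through the derivative of a $p$-adic $L$-function, and yields algebraic cycles with nonzero Selmer class when that function has a simple zero.
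Disegni-Liu proved the formula for large split primes, and we assume the same description of the cohomology of the Shimura variety as they do.

The main ingredient is an unconditional vanishing theorem for local $p$-adic heights on an arbitrary smooth projective variety over a $p$-adic field. Its proof uses Hodge-Tate theory and needs no integral model.
\end{abstract}

\maketitle

\section{Introduction}

Li-Rapoport-Zhang \cite{LRZ} introduced Hecke correspondences on unitary Rapoport-Zink spaces partly with a view toward $p$-adic heights at inert primes, and Howard \cite{How} has conjectured an arithmetic Siegel-Weil formula for the resulting translates of special cycles.
Local heights at $p$ of Hecke translates are the obstacle to proving $p$-adic Gross-Zagier formulas at nonsplit primes in dimension greater than one.

We remove this obstacle for Kudla's special cycles. The outcome is a $p$-adic arithmetic Siegel-Weil formula, and a $p$-adic arithmetic inner product formula, with no condition on how $p$ decomposes. Our argument at $p$ takes place on the generic fiber. It neither uses nor proves the conjecture of \cite{How}.

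\subsection{The arithmetic inner product formula}
\label{ss:intro complex}

Let $E/F$ be a CM extension with $F\neq\Q$, and let $G=\mathrm U(r,r)$ be the associated quasi-split unitary group.
Let $\pi$ be a tempered cuspidal automorphic representation of $G$ whose archimedean components are antiholomorphic discrete series with trivial infinitesimal character.
These are the complex conjugates of the representations in \cite{LL1}, a convention that makes all pairings bilinear.
Write $\Pi$ for the base change of $\pi$ to $\GL_{2r}(\A_E)$.
Write $\pi_1$ for the space of antiholomorphic forms in $\pi$, and $\pi_2$ for the space of forms $g\mapsto\overline{\xi(g^\dagger)}$ with $\xi\in\pi_1$, where $\dagger$ is conjugation by $\mathrm{diag}(1_r,-1_r)$.

Let $V$ be a Hermitian space over $E$ of dimension $2r$, of signature $(2r-1,1)$ at one archimedean place and positive definite at the others.
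It determines smooth projective Shimura varieties $X_L$ over $E$ of dimension $2r-1$, indexed by neat compact open subgroups $L\subset \mathrm U(V)(\A_f)$.
A Schwartz function $\phi\in S(V_f^r)^L$ determines special cycles $Z_T(\phi)$ of codimension $r$, indexed by $r\times r$ Hermitian matrices.
By a recent theorem of Raum \cite{Rau}, their generating series is a holomorphic automorphic form on $G$ with values in the Chow group.
Its integral against $\xi\in\pi_i$ is the \emph{arithmetic theta lift}
\[
\Theta(\xi,\phi)\in \mathrm{CH}^r(X_L)_\C .
\]

Take $\xi=\xi_1\otimes\xi_2\in\pi_1\otimes\pi_2$ and $\Phi=\phi_1\otimes\phi_2$, and let $\Sigma$ be a finite set of places of $F$, containing the archimedean ones, outside of which all data are unramified.
Under suitable hypotheses, Li-Liu \cite{LL1,LL2} deduced from the arithmetic Siegel-Weil formula of Li-Zhang \cite{LZ} that the normalized Beilinson-Bloch height pairing of $\Theta(\xi_1,\phi_1)$ and $\Theta(\xi_2,\phi_2)$ is
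\[
\frac{d}{ds}L^\Sigma(s,\Pi)\Big|_{s=1/2}\cdot\frac{\fZ_\Sigma(\xi,f_\Phi)}{b^\Sigma(1)} .
\]
The doubling zeta integral $\fZ_\Sigma$ and the product of abelian $L$-values $b^\Sigma$ are recalled in \S\ref{ss:doubling}.

\subsection{The $p$-adic formula}

Fix any prime $p$ and an isomorphism $\C\cong\C_p$. From now on $\Sigma$ also contains the places above $p$.

\begin{hypothesis}\label{hyp}
Outside of \S\ref{s:local} we assume the following.
\begin{enumerate}
\item
The representation $\pi_p$ embeds into the normalized induction, from the Siegel parabolic, of an unramified tempered representation $\tau$ of $\GL_r(E_p)$, and
\[
\alpha=|p|_{E_p}^{-r^2/2}\,\omega_\tau(p)
\]
is a $p$-adic unit. Here $\omega_\tau$ is the central character.
\item
Each finite place $v\nmid p$ of $F$ that is nonsplit in $E$ satisfies the conditions of \cite[Assumption 1.3]{LL2}.
That is, $v$ has odd residue characteristic.
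If $v$ ramifies in $E$, then it is unramified over $\Q$, and $\pi_v$ has a nonzero vector fixed by the stabilizer of $\co_{E_v}^{2r}$.
If $v$ is inert, then $\pi_v$ is unramified or almost unramified.
The set $S$ of places where $\pi_v$ is almost unramified consists of places that are unramified over $\Q$ and lie in the set $\mathtt V_F^\heartsuit$ of \cite[Definition 1.1]{LL2}.
\item
The integer $r[F:\Q]+\#S$ is odd, and $S$ is the set of finite places at which the Hermitian space $V$ is not split.
\item
The $p$-adic \'etale cohomology of $X_L$ satisfies \cite[Hypothesis 6.6]{LL1} for $\pi$ and its contragredient.
\end{enumerate}
\end{hypothesis}

Condition (1) says that $\pi$ is ordinary for the Siegel parabolic, and the parity condition in (3) says that the root number is $-1$.
Condition (4) says that the part of the middle cohomology belonging to $\pi$ is, up to semisimplification, the expected sum of Galois representations attached to the cuspidal summands of $\Pi$.
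It is expected to follow from work of Kisin-Shin-Zhu. It is also assumed in \cite{DL,LL1,LL2}, and we do not prove it.

Let $\Gamma$ be the maximal pro-$p$ quotient of the Galois group of the maximal totally real abelian extension of $F$ unramified outside $p$.
In \S\ref{ss:measure} we construct a bounded $\C_p$-valued measure $\Lp^\Sigma$ on $\Gamma$ such that
\begin{equation}\label{interpolation}
\int_\Gamma\chi\,d\Lp^\Sigma=\frac{L^\Sigma(1/2,\Pi\otimes\chi_E)}{\gamma(1/2,\tau\otimes\chi_E,\psi_E)}
\end{equation}
for all finite order characters $\chi$, where $\chi_E=\chi\circ\Nm_{E/F}$. We do not divide by a period, and we make no claim about fields of definition.

A continuous homomorphism $\lambda:\Gamma\to\Z_p$ determines a derivative
$\partial_\lambda\Lp^\Sigma=\int\lambda\,d\Lp^\Sigma$ at the trivial character.
It also determines a Nekov\'a\v r height pairing $\langle-,-\rangle_\lambda$, which we normalize in \S\ref{ss:height}.

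\begin{bigtheorem}\label{Thm A}
Assume Hypothesis \ref{hyp}. The measure $\Lp^\Sigma$ has total mass zero, and for all $\lambda$ and all $\xi$, $\Phi$, $\Sigma$ as above we have
\[
\big\langle\Theta(\xi_1,\phi_1),\Theta(\xi_2,\phi_2)\big\rangle_\lambda
=\gamma(1/2,\tau,\psi_E)\cdot\partial_\lambda\Lp^\Sigma\cdot\frac{\fZ_\Sigma(\xi,f_\Phi)}{b^\Sigma(1)} .
\]
\end{bigtheorem}

Let $\rho$ be the semisimple $p$-adic representation of $\Gal(\overline E/E)$ with $L(s,\rho)=L(s+1/2,\Pi)$. The next statement is predicted by the $p$-adic Beilinson-Bloch-Kato conjecture. Its proof does not use \cite{Rau}.

\begin{bigtheorem}\label{Thm B}
Assume Hypothesis \ref{hyp}, and suppose $\partial_\lambda\Lp^\Sigma\neq0$ for some $\lambda$.
Then some $X_L$ carries a homologically trivial combination of special cycles with nonzero $p$-adic Abel-Jacobi class, and $H^1_f(E,\rho)\neq0$.
\end{bigtheorem}

The first formula of this kind is due to Perrin-Riou \cite{PR}, for modular curves and split $p$.
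For Shimura curves the splitting condition was removed by Disegni \cite{Dis}, after a special case had been obtained by Kobayashi \cite{Kob}.
In higher dimension, Disegni-Liu \cite{DL} proved Theorems \ref{Thm A} and \ref{Thm B} when every $p$-adic place of $F$ splits in $E$, when $p>2r$, and when the split places at which $\pi$ ramifies lie in $\mathtt V_F^\heartsuit$.
We need none of these three conditions.
The formula of Disegni-Zhang \cite{DZ} for diagonal cycles is likewise restricted to split $p$.

\subsection{Local heights at $p$}

We follow the outline of \cite{PR} and \cite{DL}, and compare heights of special cycles with the derivative of a $p$-adic family of Eisenstein series.
The nonsplit places prime to $p$ are handled by quoting \cite{LZ,LL1,LL2}.
What has to be shown is that the local heights at $p$ tend to zero under the powers of a Hecke operator at $p$.

The translated cycles are norms from anticyclotomic extensions of $E$.
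At a split place these extensions are locally close to the cyclotomic one, and this is what drives Perrin-Riou's argument.
At a nonsplit place the two towers are independent.
We show that the choice of tower is irrelevant, provided that both cycles are norms and that they stay apart $p$-adically.

Let $X$ be a smooth projective variety over a finite extension $K$ of $\Q_p$.
Consider two disjoint homologically trivial cycles on $X$, of codimension $r$ and of dimension $r-1$.
Suppose their Abel-Jacobi classes are equipped with data, called a \emph{frame} $e$ and a \emph{coframe} $\ell$ in Definition \ref{def:frame}, that make them compatible with a fixed Galois submodule $\sH^+\subset H^{2r-1}(X_{\overline K},\Z_p(r))$.
Then they have a linking class $u(e,\ell)$ in the $p$-adic completion of $K^\times$. Local $p$-adic heights are logarithms of such classes.

\begin{bigtheorem}\label{Thm C}
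Let $K_\infty=\bigcup K_N$ be a ramified $\Z_p$-extension of $K$, let $\mathcal U$ be a quasi-compact open subset of the adic space of $X$, and let $\lambda:K^\times\to\Z_p$ be a continuous homomorphism.
For each $N$, let $e_N$ be a frame over $K_N$ supported outside $\mathcal U$, and let $\ell_N$ be a coframe over $K_N$ supported inside $\mathcal U$. Then
\[
\lim_{N\to\infty}\lambda\big(u(\Nm_{K_N/K}e_N,\Nm_{K_N/K}\ell_N)\big)=0 .
\]
\end{bigtheorem}

We prove Theorem \ref{Thm C} in \S\ref{s:local}.
The idea is to twist $e_N$ by a character of $\Gal(K_\infty/K)$ that is not Hodge-Tate.
The twisted class nearly vanishes in cohomology with coefficients in $\co^+/p^m$, and an argument of Coates-Greenberg \cite{CG} converts this into a congruence for the height. The untwisted statement follows because there are infinitely many such characters.

In \S\ref{s:analytic} we construct $\Lp^\Sigma$. The Whittaker function that we use at $p$ is a generalized representation density in the sense of \cite{How}.
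In \S\ref{s:cycles} we check that special cycles satisfy the hypotheses of Theorem \ref{Thm C}, using the Hodge-Tate period map to produce $\mathcal U$.
In \S\ref{s:ASW} we prove the $p$-adic arithmetic Siegel-Weil formula, Theorem \ref{thm:ASW}, and deduce Theorems \ref{Thm A} and \ref{Thm B}.

\subsection{Notation}

The absolute Galois group of a field $K$ is $G_K$, and $\Q_p(1)$ has Hodge-Tate weight $1$.
We write $\A$ and $\A_f$ for the ad\`eles and finite ad\`eles of $F$, and set $V_f=V\otimes_F\A_f$, $E_p=E\otimes\Q_p$ and $\co_p=\co_E\otimes\Z_p$.
Places of $F$ are called $v$ and places of $E$ are called $w$, with uniformizers $\varpi_v,\varpi_w$ and residue cardinalities $q_v,q_w$.
We regard $\Gamma$ as a quotient of $\A^\times$.
The standard additive character of $\A/F$ is $\psi$, and $\psi_E=\psi\circ\mathrm{Tr}_{E/F}$.

For a matrix $a$ we set $a^*={}^t\overline a$. The moment matrix $T(x)$ of a tuple $x$ of vectors in $V$ is normalized so that $T(xa)=a^*T(x)a$, and $T>0$ means that $T$ is totally positive definite.

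\section{Linking classes over a $p$-adic field}
\label{s:local}

This section contains the proof of Theorem \ref{Thm C}. It is independent of the rest of the paper.

\subsection{Frames}
\label{ss:frames}

Let $X$ be a smooth projective equidimensional variety over a field $K$ of characteristic zero, and fix $r\ge1$.
Abbreviate $H^i(Y)=H^i(Y_{\overline K},\Z_p(r))$, and similarly for relative cohomology.
Set $\sH=H^{2r-1}(X)$, and fix a $G_K$-stable submodule $\sH^+\subset\sH$ with torsion-free quotient.

Let $S_1,S_2\subset X$ be disjoint closed subschemes, with $S_1$ of pure codimension $r$ and $S_2$ of pure dimension $r-1$.
Denote by $H^{2r-1}(X,S_2)^+$ the preimage of $\sH^+$ in $H^{2r-1}(X,S_2)$.
Cohomology with supports in $S_1$ vanishes in degrees below $2r$, and the cohomology of $S_2$ vanishes in degrees above $2r-2$. Hence there is an exact sequence
\begin{equation}\label{mixed}
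0\to H^{2r-1}(X,S_2)^+\to H^{2r-1}(X\smallsetminus S_1,S_2)\to H^{2r-1}(X\smallsetminus S_1)/\sH^+\to0 .
\end{equation}

\begin{definition}\label{def:frame}
Let $K'/K$ be a finite extension.
A \emph{frame} over $K'$ supported on $S_1$ is a $G_{K'}$-fixed element
$e\in H^{2r-1}(X\smallsetminus S_1)/\sH^+$.
A \emph{coframe} over $K'$ supported on $S_2$ is a $G_{K'}$-equivariant linear map
$\ell:H^{2r-1}(X,S_2)^+\to\Z_p(1)$.
Their \emph{linking class} is
\[
u(e,\ell)=\ell_*(\partial e)\in H^1(K',\Z_p(1)),
\]
where $\partial$ is the connecting map of \eqref{mixed}. Rational frames and coframes are defined in the same way after inverting $p$.
\end{definition}

The residue of $e$ is a homologically trivial cycle $Z_1$ supported on $S_1$, and we call $e$ a frame of $Z_1$.
The restriction of $\ell$ to $H^{2r-2}(S_2)$ is the trace map of a cycle $Z_2$ supported on $S_2$.
For example, if $X$ is a curve, $\sH^+=0$, and $e$ is the Kummer class of a function $f$, then $u(e,\ell)$ is, up to sign, the Kummer class of $f(Z_2)$.

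The linking class is bilinear, Galois equivariant, and unaffected by enlarging $S_1$ or $S_2$.
We write $\Nm$ both for the sum of the Galois conjugates of a frame or coframe and for corestriction.
If $e$ is defined over $K$ and $\ell$ over $K'$, the projection formula gives
\begin{equation}\label{projection}
u(e,\Nm\ell)=\Nm u(e,\ell),
\end{equation}
and likewise with the roles of $e$ and $\ell$ exchanged.

\subsection{Two lemmas from Hodge-Tate theory}

For the rest of \S\ref{s:local}, let $K$, $K_\infty$, $\mathcal U$ and $\lambda$ be as in Theorem \ref{Thm C}.
We extend $\lambda$ to $H^1(K,\Z_p(1))$ by Kummer theory.
Let $\ob$ be the ring of integers of $\overline K$, and let $\fm$ be its maximal ideal.
The first lemma is a twisted form of the argument of \cite{CG} for the multiplicative group.

\begin{lemma}\label{lem:CG}
For every $a\ge1$ there are integers $m$ and $N_0$ with the following property.
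If $N\ge N_0$, and if $u\in H^1(K_N,\Z_p(1))$ maps to zero in $H^1(K_N,\ob/p^m(1))$, then $\lambda(\Nm u)\in p^a\Z_p$.
\end{lemma}

\begin{proof}
Set $M=\big((1+\fm)/(1+p^2\fm)\big)(-1)$. The logarithm gives an exact sequence of discrete $G_K$-modules
\begin{equation}\label{log sequence}
0\to\Q_p/\Z_p\to M\to(\overline K/p^2\fm)(-1)\to0 .
\end{equation}

We claim that $H^1(K_\infty,M)=0$. Let $\fm_\infty$ be the maximal ideal of $\co_{K_\infty}$. It is flat, equals its own square, and generates $\fm$.
The module $M$ is an increasing union of submodules that have finite filtrations with graded pieces
\[
(p^s\fm/p^{s'}\fm)(-1)=\fm_\infty\otimes_{\co_{K_\infty}}P,\qquad P=(p^s\ob/p^{s'}\ob)(-1),
\]
for rational numbers $0<s<s'\le2s$.
By \cite[\S3.2]{Tat}, every element of $\fm_\infty$ is the trace of an integer from any given finite extension of $K_\infty$. Therefore $\fm_\infty$ kills $H^1(K_\infty,P)$, and so
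$H^1(K_\infty,\fm_\infty\otimes P)=\fm_\infty\otimes H^1(K_\infty,P)=0$. The claim follows.

Let $y\in H^1(K,\Q_p/\Z_p)$ correspond to $p^{-a}\lambda$ under local class field theory.
By the claim, there is an $N_0$ such that $y|_{K_{N_0}}$ is the boundary of a $G_{K_{N_0}}$-fixed element $b$ of the last term of \eqref{log sequence}.
Choose $m$ with $p^mb=0$. Multiplication by $b$ factors as
\[
\Z_p(1)\to\ob/p^m(1)\to\overline K/p^2\fm ,
\]
so any $u$ as in the statement satisfies $u\cup b=0$. Thus $u\cup y=-\partial(u\cup b)$ vanishes in $H^2(K_N,\mu_{p^\infty})$. The invariant of this class is $\pm p^{-a}\lambda(\Nm u)$.
\end{proof}

Set $\Delta=\Gal(K_\infty/K)$, and let $\varepsilon$ be the cyclotomic character.
Call a continuous character $\eta:\Delta\to1+2p\Z_p$ \emph{generic} if $\eta\varepsilon^j$ has infinite order on inertia for every $j\in\Z$.
As $K_\infty/K$ is ramified, each $j$ excludes at most one $\eta$. Hence there are uncountably many generic characters.

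We call a family of abelian groups indexed by $m\ge1$ \emph{bounded} if one power of $p$ kills all of them.

\begin{lemma}\label{lem:Tate}
Let $\eta$ be generic, and fix $i\ge0$. The following families are bounded:
\begin{enumerate}
\item
$H^i(K,M\otimes\ob/p^m\otimes\eta)$, where $M$ is a finitely generated $\Z_p$-module with a continuous action of $G_K$ such that $M[1/p]$ is Hodge-Tate;
\item
$H^i(Y_{\mathrm{et}},\co^+/p^m(r)\otimes\eta)$, where $Y$ is a smooth, quasi-compact, separated rigid space over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tate's theorem \cite[\S3.3]{Tat} says that the continuous cochain complex of $G_K$ with values in $\C_p(j)\otimes\eta$ is exact.
It is a complex of Banach spaces, so by the open mapping theorem each cohomology group of its complex of unit balls is killed by a power of $p$.
Reducing modulo $p^m$ proves (1) for $M=\Z_p(j)$.
In general $M\otimes\co_{\C_p}$ receives an equivariant map from a finite sum of modules $\co_{\C_p}(j)$, with kernel and cokernel killed by a power of $p$. This proves (1).

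For (2), \v Cech spectral sequences reduce us to an affinoid $Y=\mathrm{Spa}(A,A^\circ)$ that maps to a torus of dimension $d$ by a composite of rational embeddings and finite \'etale maps.
Extracting all $p$-power roots of the coordinates gives an affinoid perfectoid $\Z_p(1)^d$-cover of $Y_{\C_p}$, with ring $A_\infty$.
By \cite[Lemma 6.18]{Sch1}, the inclusion $A\widehat\otimes\C_p\to A_\infty$ induces an isomorphism on the continuous cohomology of $\Z_p(1)^d$.
Combining the open mapping theorem with the almost acyclicity of $\co^+/p^m$ on affinoid perfectoids, we obtain $G_K$-equivariant maps
\[
\big(A^\circ\otimes_{\co_K}\ob/p^m(-j)\big)^{\binom dj}\to H^j(Y_{\C_p},\co^+/p^m)
\]
with bounded kernels and cokernels.
As $A^\circ/p^m$ is free over $\co_K/p^m$, the source is a direct sum of copies of $\ob/p^m(-j)$. Now apply (1) and the Hochschild-Serre spectral sequence.
\end{proof}

\subsection{The vanishing theorem}

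Fix a topological generator $\sigma\in\Delta$. For a frame $e$ over $K_N$ and a character $\eta$ as above, set
\[
e^\eta=\sum_{i=0}^{p^N-1}\eta(\sigma)^i\,\sigma^ie .
\]

\begin{proposition}\label{prop:twisted}
Let $\eta$ be generic. There is an integer $c$, depending only on $X$, $\sH^+$, $\mathcal U$ and $\eta$, with the following property.
Let $N\ge m$, let $e$ be a frame over $K_N$ supported outside $\mathcal U$, and let $\ell$ be a coframe over $K_N$ supported inside $\mathcal U$.
Then $p^c\,u(e^\eta,\ell)$ maps to zero in $H^1(K_N,\ob/p^m(1))$.
\end{proposition}

\begin{proof}
Let $S_1$ and $S_2$ be the supports of $e$ and $\ell$. Let $\mathcal F$ be one of the \'etale sheaves $\Z/p^m(r)$ and $\co^+/p^m(r)$.
Let $Y$ be one of the adic spaces $X$, $\mathcal U$, $S_2$; for the first sheaf we also allow the scheme $X\smallsetminus S_1$, and we identify the algebraic and analytic cohomology of proper schemes.
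Using functorial resolutions, represent the geometric cohomology of $Y$ by a complex $C(Y,\mathcal F)$ of discrete $G_K$-modules.

Define a subcomplex $C^+(\mathcal F)\subset C(X,\mathcal F)$ as follows. It is everything in degrees less than $2r-1$, and zero in degrees greater than $2r-1$. In degree $2r-1$ it consists of the cocycles whose class lies in the image of $\sH^+$ for the first sheaf, and in the image of $\sH^+\otimes\ob$ for the second.
Denote the cone of $C^+(\mathcal F)\to C(Y,\mathcal F)$ by $Q(Y)$ for the first sheaf, and by $Q'(Y)$ for the second. We obtain a commutative diagram
\begin{equation}\label{Q diagram}
\begin{tikzcd}
Q(X\smallsetminus S_1)\ar[r]&Q(\mathcal U)\ar[r]\ar[d]&Q(S_2)\ar[d]\\
&Q'(\mathcal U)\ar[r]&Q'(S_2).
\end{tikzcd}
\end{equation}

We first express the linking class through the top row.
The cohomology of $Q(X\smallsetminus S_1)$ lies in degrees $\ge2r-1$, and in degree $2r-1$ it is the analogue modulo $p^m$ of the last term of \eqref{mixed}.
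A frame over $K_N$ therefore defines a class in the hypercohomology group $H^{2r-1}(K_N,Q(X\smallsetminus S_1))$.

The cohomology of $Q(S_2)$ lies in degrees $\le2r-2$. In degree $2r-2$ it is the preimage of $\sH^+/p^m$ in $H^{2r-1}(X_{\overline K},S_{2,\overline K};\Z/p^m(r))$.
This preimage equals $H^{2r-1}(X,S_2)^+/p^m$, by the universal coefficient sequence, because $H^{2r}(X,S_2)=H^{2r}(X)$ and $\sH/\sH^+$ is torsion-free.
Thus $\ell$ defines a morphism
\[
Q(S_2)\to\Z/p^m(1)[2-2r]
\]
in the derived category of $G_{K_N}$-modules.
The fiber of $Q(X\smallsetminus S_1)\to Q(S_2)$ computes the cohomology of the pair $(X\smallsetminus S_1,S_2)$, and its long exact sequence is the analogue of \eqref{mixed} modulo $p^m$.
Consequently the top row of \eqref{Q diagram}, followed by $\ell$, sends the class of $e^\eta$ to $\pm u(e^\eta,\ell)$ modulo $p^m$.

Since $N\ge m$, the character $\eta$ is trivial modulo $p^m$ on $G_{K_N}$, and $\eta(\sigma)\sigma e^\eta\equiv e^\eta$ modulo $p^m$.
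So the class of $e^\eta$ is the restriction to $K_N$ of a class in $H^{2r-1}(K,Q(X\smallsetminus S_1)\otimes\eta)$. We claim that the groups
\begin{equation}\label{bounded group}
H^{2r-1}(K,Q'(\mathcal U)\otimes\eta),
\end{equation}
which do not involve $S_1$, $S_2$ or $N$, form a bounded family.
The complex $C(\mathcal U,\co^+/p^m(r))$ contributes a bounded family by Lemma \ref{lem:Tate}(2).
By the primitive comparison theorem \cite[Theorem 5.1]{Sch1}, the cohomology groups of $C^+(\co^+/p^m(r))$ agree, up to bounded kernels and cokernels, with $M\otimes\ob/p^m$ for $M=\sH^+$ or $M=H^i(X)$.
These $M$ are Hodge-Tate, so Lemma \ref{lem:Tate}(1) completes the proof of the claim.

Let $p^{c_0}$ kill \eqref{bounded group}. By \eqref{Q diagram}, it kills the image of $e^\eta$ in $H^{2r-1}(K_N,Q'(S_2))$.
The primitive comparison theorem also holds for the possibly singular proper scheme $S_2$, by \cite[Theorems 3.13 and 3.17]{Sch2}.
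Hence the cone of
\[
Q(S_2)\otimes_{\Z_p}\ob\to Q'(S_2)
\]
has cohomology killed by $p$ and concentrated in degrees $\ge-2$.
It follows that $p^{c_0+2r+1}$ kills the image of $e^\eta$ in $H^{2r-1}(K_N,Q(S_2)\otimes\ob)$. Applying $\ell\otimes1$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm C}]
Define polynomials
\[
P_N(t)=\sum_{i=0}^{p^N-1}\lambda\big(\Nm u(\sigma^ie_N,\ell_N)\big)(1+t)^i\in\Z_p[[t]].
\]
By \eqref{projection}, the number in the theorem is $P_N(0)$. For generic $\eta$ we have
\[
P_N(\eta(\sigma)-1)=\lambda\big(\Nm u(e_N^\eta,\ell_N)\big).
\]
This tends to zero, by Proposition \ref{prop:twisted} and Lemma \ref{lem:CG}, because $c$ does not depend on $m$ or $N$.
Thus every limit point of the sequence $P_N$ in the compact ring $\Z_p[[t]]$ has infinitely many zeros in $p\Z_p$, and so vanishes by Weierstrass preparation. Hence $P_N\to0$, and in particular $P_N(0)\to0$.
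\end{proof}

\section{The $p$-adic $L$-function}
\label{s:analytic}

We construct $\Lp^\Sigma$ by the doubling method. When $p$ is split this is the construction of \cite{DL}, which has its origins in \cite{BS,EHLS}. We arrange the calculation at $p$ so that it applies to all splitting types at once.

\subsection{The doubling integral}
\label{ss:doubling}

Let $\mathrm U(k,k)$ be the group of $g\in\GL_{2k}(E)$ with $g\bw g^*=\bw$, and set
\[
\bw=\begin{pmatrix}&1_k\\-1_k&\end{pmatrix},\qquad
m(a)=\begin{pmatrix}a&\\&(a^*)^{-1}\end{pmatrix},\qquad
n(b)=\begin{pmatrix}1_k&b\\&1_k\end{pmatrix}.
\]
Let $G^\square=\mathrm U(2r,2r)$, and let $\iota:G\times G\to G^\square$ be the embedding that is block diagonal in each of the four $2r\times2r$ blocks.

All holomorphic forms will have the weight $\kappa=\det^r\boxtimes\det^{-r}$ on $\mathrm U(k)\times\mathrm U(k)$ at each archimedean place.
Their Fourier coefficients $a_T(\varphi,g)$, for $g$ a finite adelic point, are taken with respect to the archimedean functions
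\[
n(b)m(a)h\mapsto|\det a|_E^r\,\psi_\infty(\tr Tb)\,\exp\big(-2\pi\,\mathrm{Tr}_{F/\Q}\tr a^*Ta\big)\,\kappa(h).
\]
For a form $\varphi$ on $G\times G$ we write the coefficients as $a_{T_1,T_2}(\varphi,g)$. We denote by $(\xi,\varphi)$ the integral of $\varphi$ against $\xi\in\pi_1\otimes\pi_2$.

For a finite order character $\chi$ of $\Gamma$, let $I(\chi)=\otimes I_v(\chi)$ be the space of smooth functions on $G^\square(\A)$ with
\[
f(m(a)n(b)g)=\chi_E(\det a)\,|\det a|_E^r\,f(g).
\]
We always take $f_\infty$ to be the vector of weight $\kappa$ with $f_\infty(1)=1$.
Let $\Eis(f)$ be the pullback under $\iota$ of the central value of the Siegel Eisenstein series of $f$.
The local Whittaker functionals are
\[
W_T(f_v)=\int_{\Herm_{2r}(E_v)}f_v(\bw n(b))\,\psi(-\tr Tb)\,db .
\]
The Weil representation $\omega$, formed with $\psi$ and the trivial splitting character, attaches to $\Phi\in S(V_f^{2r})$ the section $f_\Phi\in I(1)$ with finite part $g\mapsto(\omega(g)\Phi)(0)$.

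Let $\delta\in G^\square(F)$ be an integral matrix whose lower half, in $r\times r$ blocks, is
$\left(\begin{smallmatrix}1&1&0&0\\0&0&1&-1\end{smallmatrix}\right)$.
Set $\mathcal B(\xi_1,\xi_2)=\int_{G(F)\backslash G(\A)}\xi_1(g)\xi_2(g^\dagger)\,dg$ and
\[
\fZ_\Sigma(\xi,f)=\int_{G(F_\Sigma)}f(\delta\iota(g,1))\,\mathcal B(g\xi_1,\xi_2)\,dg .
\]
For pure tensors this is a product of local integrals $\fZ_v$. We write it as $\fZ_p\fZ_\Sigma^p$, where $\fZ_p$ collects the places above $p$.
If all data are unramified outside $\Sigma$, the basic identity of the doubling method is
\begin{equation}\label{doubling}
(\xi,\Eis(f))=\frac{L^\Sigma(1/2,\Pi\otimes\chi_E)}{b^\Sigma(\chi)}\,\fZ_\Sigma(\xi,f),\qquad
b^\Sigma(\chi)=\prod_{i=1}^{2r}L^\Sigma(i,\chi^2\eta_{E/F}^i),
\end{equation}
where $\eta_{E/F}$ is the quadratic character of $E/F$.
The local integrals converge absolutely because $\pi$ is tempered, and the archimedean ones are nonzero. See \cite[\S3]{LL1} and \cite{Yam} for these facts.

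\subsection{The section at $p$}
\label{ss:section}

Choose a basis $(x^+,x^-)\in V_p^r\times V_p^r$ of the split space $V_p$ with moment matrix
$\left(\begin{smallmatrix}0&1_r\\1_r&0\end{smallmatrix}\right)$.
Define compact open subsets of $V_p^r$ by
\[
C_1=x^+\GL_r(\co_p)+x^-\,p\mathrm M_r(\co_p),\qquad
C_2=x^-\GL_r(\co_p)+x^+\,p\mathrm M_r(\co_p).
\]
Let $\fh=\{p(z+z^*):z\in\mathrm M_r(\co_p)\}$, and let $\fn\subset\Herm_r(E_p)$ be the dual lattice of $\fh$ under $\psi\circ\tr$. Set
\[
\Omega=\left\{T=\begin{pmatrix}T_1&B\\B^*&T_2\end{pmatrix}:T_1,T_2\in\fh,\ B\in\GL_r(\co_p)\right\}.
\]
This is a compact open set of nonsingular matrices. We always name the blocks of a $2r\times 2r$ Hermitian matrix $T$ in this way.

\begin{lemma}\label{lem:density}
The image of the Haar measure on $C_1\times C_2$ under $x\mapsto T(x)$ is $c_p\one_\Omega(T)\,dT$ for some constant $c_p>0$.
\end{lemma}

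\begin{proof}
Let $J\subset\GL_{2r}(\co_p)$ be the group of matrices whose off-diagonal blocks are divisible by $p$, so that $C_1\times C_2=(x^+,x^-)J$.
Both measures in question are invariant under $J$, so it suffices to show that $J$ acts transitively on $\Omega$.

Suppose $T\in\Omega$ has $T_1\in p^k\fh$. Choose $z\in p^{k+1}\mathrm M_r(\co_p)$ with $Bz+(Bz)^*=-T_1$.
Acting by $\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$ replaces $T_1$ by $z^*T_2z\in p^{2k+2}\fh$.
Passing to the limit, we arrange that $T_1=0$.
An upper unipotent element of $J$ now removes $T_2$, and a block diagonal one makes $B=1_r$.
\end{proof}

In the language of \cite{How}, the lemma says that the representation density of $T$ with respect to $C_1\times C_2$ is a constant multiple of $\one_\Omega(T)$.

Let $f_{\chi,p}\in I_p(\chi)$ be the section supported on the big Bruhat cell with
\[
f_{\chi,p}(\bw n(b))=c_p\int_\Omega\chi_E(\det B)\,\psi(\tr Tb)\,dT ,
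\]
so that $W_T(f_{\chi,p})=c_p\one_\Omega(T)\chi_E(\det B)$.
The big cell is dense, so Lemma \ref{lem:density} shows that $f_{1,p}$ is the section attached to $\one_{C_1}\otimes\one_{C_2}$.

For any $f\in I_p(\chi)$ supported on the big cell we have
\begin{equation}\label{equivariance}
W_T(m(a)f)=\chi_E(\det a)^{-1}|\det a|_E^r\,W_{a^*Ta}(f).
\end{equation}
It follows that $f_{\chi,p}$ is fixed by $\iota(P_0\times P_0)$, where $P_0=m(\GL_r(\co_p))\,n(\fn)$.
The group $P_0$ also fixes $\one_{C_1}$ and $\one_{C_2}$ in the Weil representation.
Choose a compact open subgroup $\mathcal K_p\subset G(F_p)$ that fixes these two functions and is the product of $P_0$ with a small subgroup of the opposite unipotent radical.

On $P_0$-fixed vectors of a smooth representation we have the Hecke operator
\[
\sum_{b\in\fn/p^2\fn}n(b)\,m(p).
\]
Let $\bU$ be its tensor square, an operator for $G\times G$.
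Any vector fixed by $P_0\times P_0$ is sent to a vector fixed by $\mathcal K_p\times\mathcal K_p$ by all sufficiently large powers of $\bU$. Indeed, its translate by $m(p^N)$ is fixed by the lower triangular part of $\mathcal K_p$ for large $N$, and then averaging over $n(\fn)$ is the same as averaging over $\mathcal K_p$.

\begin{proposition}\label{prop:zeta p}
There are $\mathcal K_p$-fixed vectors $\xi_{1,p}\in\pi_{1,p}$ and $\xi_{2,p}\in\pi_{2,p}$, and a constant $c_\xi\neq0$, such that for every $\chi$ and all sufficiently large $N$,
\[
\fZ_p(\xi_p,\bU^Nf_{\chi,p})=c_\xi\,\alpha^{2N}\,\gamma(1/2,\tau\otimes\chi_E,\psi_E)^{-1}.
\]
\end{proposition}

\begin{proof}
By Frobenius reciprocity, $\tau$ is a quotient of the normalized Jacquet module of $\pi_{1,p}$.
Jacquet's lemma and Casselman's pairing \cite[Theorems 3.3.3 and 4.3.3]{Cas} therefore give $\mathcal K_p$-fixed vectors such that
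\begin{equation}\label{asymptotics}
\mathcal B(m(z)\bw\xi_{1,p},\xi_{2,p})=|\det z|_E^{r/2}\beta(z)
\end{equation}
for all $z\in\GL_r(E_p)$ with sufficiently small entries, where $\beta$ is the zonal spherical function of $\tau$.
Explicitly, we take $\bw\xi_{1,p}$ to lift a spherical vector of $\tau$. We take $\xi_{2,p}$ to lift the dual spherical vector of $\tau^\vee$, which is a subrepresentation of the opposite Jacquet module of the contragredient.

In the rest of the proof, $\doteq$ means equality up to a nonzero constant independent of $\chi$ and $N$.
Let $\Psi_\chi$ be the function on $\mathrm M_r(E_p)$ equal to $\chi_E\circ\det$ on $\GL_r(\co_p)$ and to zero elsewhere. From \eqref{equivariance} we find
\[
W_T(\bU^Nf_{\chi,p})=c_p\one_\fh(T_1)\one_\fh(T_2)\Psi_\chi(p^{2N}B).
\]
Writing $f=\bU^Nf_{\chi,p}$ and applying Fourier inversion, we obtain
\[
f\left(\bw\,n\begin{pmatrix}y&z^*\\z&x\end{pmatrix}\right)
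\doteq|p|_{E_p}^{-2Nr^2}\one_\fn(x)\one_\fn(y)\widehat\Psi_\chi(p^{-2N}z),
\]
where $\widehat\Psi_\chi$ is the Fourier transform with respect to $\psi_E\circ\tr$.

The big cell of $G(F_p)$ consists of the elements $g=n(x)m(z)\bw n(y)$, and the Haar measure on it is $|\det z|_E^{-r}dx\,d^\times z\,dy$.
If $(A_1\ A_2)$ denotes the lower half of $\delta\iota(g,1)$, a matrix calculation gives $\det A_1=\pm\det(z^*)^{-1}$ and
$A_1^{-1}A_2=\left(\begin{smallmatrix}y&z^*\\z&x\end{smallmatrix}\right)$. Hence
\[
f(\delta\iota(g,1))=\chi_E(\det z)\,|\det z|_E^r\,f\left(\bw\,n\begin{pmatrix}y&z^*\\z&x\end{pmatrix}\right),
\]
and so
\[
\fZ_p(\xi_p,f)\doteq|p|_{E_p}^{-2Nr^2}\int\widehat\Psi_\chi(p^{-2N}z)\,\chi_E(\det z)\,\mathcal B(m(z)\bw\xi_{1,p},\xi_{2,p})\,d^\times z .
\]
For large $N$, the formula \eqref{asymptotics} holds on the support of the integrand.
The element $p\in F_p^\times$ has trivial image in $\Gamma$, so the substitution $z\mapsto p^{2N}z$ yields
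\[
\fZ_p(\xi_p,f)\doteq\alpha^{2N}\int\widehat\Psi_\chi(z)\,\chi_E(\det z)\,\beta(z)\,|\det z|_E^{r/2}\,d^\times z .
\]
This is a Godement-Jacquet integral for $\tau\otimes\chi_E$ at the central point. By the functional equation \cite{GJ}, the integral equals $\gamma(1/2,\tau\otimes\chi_E,\psi_E)^{-1}$ times
\[
\int\Psi_\chi(-z)\,\chi_E(\det z)^{-1}\beta(z^{-1})\,|\det z|_E^{r/2}\,d^\times z=\Vol(\GL_r(\co_p)).\qedhere
\]
\end{proof}

From now on $\xi_p$ denotes the vector of Proposition \ref{prop:zeta p}.

\subsection{The Eisenstein measure}
\label{ss:measure}

At each finite $v\nmid p$ choose a standard section $f_v(X)$. This is a family of sections, indexed by the value $X=\chi_v(\varpi_v)$ of an unramified character, whose restriction to the standard maximal compact subgroup is independent of $X$.
Take it to be the normalized spherical section if $v\notin\Sigma$. Together with $f_\infty$ and $f_{\chi,p}$, these choices define $f_\chi\in I(\chi)$. Set
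\[
\mathcal E_\chi=\frac{b^\Sigma(\chi)}{b^\Sigma(1)}\,\Eis(f_\chi).
\]

\begin{lemma}\label{lem:coefficients}
Each $\mathcal E_\chi$ is holomorphic. For fixed $g\in G(\A_f^p)^2$, each function $\chi\mapsto a_{T_1,T_2}(\mathcal E_\chi,g)$ is given by an element of the group ring $\C_p[\Gamma]$, whose coefficients are bounded independently of $T_1$ and $T_2$. It is zero unless $T_1,T_2>0$.
\end{lemma}

\begin{proof}
Evaluate the Eisenstein series at a point with trivial component at $p$. As $f_{\chi,p}$ is supported on the big cell, every Fourier coefficient is a product of local Whittaker functionals, and it vanishes unless $T\in\Omega$. In particular only nonsingular $T$ occur.
At the center, the archimedean factor vanishes unless $T>0$, and then it is the function of \S\ref{ss:doubling} times a constant $c_\infty$ independent of $T$; see \cite[\S4]{Liu}. By weak approximation, $\mathcal E_\chi$ is holomorphic.

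Writing $W_{T,v}(X)=W_T(\iota(g_v)f_v(X))$, we have
\begin{equation}\label{coefficient}
a_{T_1,T_2}(\mathcal E_\chi,g)=c_\infty c_p\sum_T\chi_{E,p}(\det B)\,\frac{b^\Sigma(\chi)}{b^\Sigma(1)}\prod_{v\nmid p\infty}W_{T,v}(\chi(\varpi_v)).
\end{equation}
The sum is over $T>0$ in $\Omega$ with diagonal blocks $T_1,T_2$, and it has finitely many nonzero terms. The product is understood by analytic continuation.

For nonsingular $T$, the integral defining $W_{T,v}(X)$ may be taken over a large lattice \cite{Kar}.
It is then a finite sum of values of $f_v$ on the maximal compact subgroup, multiplied by roots of unity and by powers of $X$ and $q_v^{1/2}$.
So $W_{T,v}$ is a Laurent polynomial whose coefficients are $p$-adically bounded independently of $T$.
If $v\notin\Sigma$ and $g_v$ is integral, the product of $W_{T,v}(X)$ with the Euler factor of $b^\Sigma$ at $v$ lies in $\Z[1/q_v][X]$, and it equals $1$ when $T$ is unimodular at $v$ \cite[Theorem 13.6]{Shi}. The lemma follows from \eqref{coefficient}.
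\end{proof}

Choose a level $\mathcal K^p\subset G(\A_f^p)$ that fixes every $\mathcal E_\chi$ in both variables, and set $\mathcal K=\mathcal K^p\mathcal K_p$.
Call $g\in G(\A_f^p)^2$ a \emph{split cusp} if $g_v=1$ outside a finite set of places that split in $E$.
By strong approximation for $\mathrm{SU}(r,r)$, Hilbert's Theorem 90 and the Chebotarev theorem, a holomorphic form of level $\mathcal K\times\mathcal K$ is determined by its coefficients at finitely many split cusps.

For a holomorphic form $\varphi$ fixed by $P_0\times P_0$, a direct calculation gives
\begin{equation}\label{U coefficients}
a_{T_1,T_2}(\bU\varphi,g)=\one_\fh(T_1)\one_\fh(T_2)\,a_{p^2T_1,p^2T_2}(\varphi,m(p)^{-1}g).
\end{equation}
Here $m(p)$ is viewed diagonally in $G(\A_f^p)^2$, where $m(p)^{N!}$ tends to $1$.
Enlarge our finite set of cusps to a finite set that is stable under $m(p)$ modulo the level, and let $\|\varphi\|$ be the supremum of the $p$-adic absolute values of the coefficients at these points.
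Then \eqref{U coefficients} defines an operator of norm at most $1$ on the Banach space of bounded Fourier expansions.

Let $\mathcal M$ be the finite dimensional space of holomorphic forms of level $\mathcal K\times\mathcal K$ with finite norm.
The limit $\bU^\infty=\lim\bU^{N!}$ exists on $\mathcal M$. Hence it exists on every bounded form that some power of $\bU$ sends into $\mathcal M$, and on the closure of the space of such forms. It takes values in $\mathcal M$.

By Lemma \ref{lem:coefficients}, there is a bounded measure $\mathcal E$ on $\Gamma$, with values in this closure, such that $\int\chi\,d\mathcal E=\mathcal E_\chi$.
Thus $\bU^\infty\mathcal E$ is a bounded measure with values in $\mathcal M$.
Setting $\partial_\lambda\mathcal E=\int\lambda\,d\mathcal E$, we have $\bU^\infty\partial_\lambda\mathcal E=\int\lambda\,d(\bU^\infty\mathcal E)$.

Let $\xi$ have component $\xi_p$ at $p$ and be unramified outside $\Sigma$. As $\alpha^{N!}\to1$, Proposition \ref{prop:zeta p} and \eqref{doubling} give
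\begin{equation}\label{master}
(\xi,\bU^\infty\mathcal E_\chi)=c_\xi\cdot\frac{L^\Sigma(1/2,\Pi\otimes\chi_E)}{\gamma(1/2,\tau\otimes\chi_E,\psi_E)}\cdot\frac{\fZ^p_\Sigma(\xi,f_\chi)}{b^\Sigma(1)} .
\end{equation}

\begin{proposition}\label{prop:Lp}
There is a unique bounded measure $\Lp^\Sigma$ on $\Gamma$ satisfying \eqref{interpolation}.
\end{proposition}

\begin{proof}
At each finite $v\in\Sigma$ prime to $p$, choose vectors with $\mathcal B(\xi_{1,v},\xi_{2,v})\ne0$, and a small compact open subgroup $\mathcal K_v'$ fixing $\xi_{1,v}$.
Let $f_v(X)$ be the section that equals $1$ on $\delta\iota(\mathcal K_v',1)$ and is supported on the translates of this set by the Siegel parabolic.
It is standard, and $\fZ^p_\Sigma(\xi,f_\chi)$ is a nonzero constant independent of $\chi$. Now apply \eqref{master}.
\end{proof}

\section{Heights of special cycles}
\label{s:cycles}

In this section we show that the places above $p$, and the split places away from $p$, contribute nothing in the limit to the heights of special cycles.
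Except in the definition of the height pairing, we work at a level $L=L^pL_p$, where $L_p$ is the principal congruence subgroup of level $p^2$ for the lattice spanned by $x^+$ and $x^-$. This group stabilizes $C_1$ and $C_2$.

\subsection{Two properties of special cycles}

Given an $r\times r$ Hermitian matrix $T>0$, choose $x\in V^r$ with $T(x)=T$, and let $V_x$ be its orthogonal complement.
For $h\in\mathrm U(V)(\A_f)$, the Shimura variety of $\mathrm U(V_x)$ of level $\mathrm U(V_x)(\A_f)\cap hLh^{-1}$ maps to $X_L$. Let $Z(x,h)$ be the pushforward of its fundamental cycle. Then
\[
Z_T(\phi)=\sum_{h\in\mathrm U(V_x)(\A_f)\backslash\mathrm U(V)(\A_f)/L}\phi(h^{-1}x)\,Z(x,h).
\]
We say that $Z(x,h)$ has \emph{type $i$} if $h_p^{-1}x\in C_i$, and that $\phi$ has type $i$ if it has the form $\phi^p\otimes\one_{C_i}$.
Hecke correspondences away from $p$ preserve both the type and the matrix $T$.
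If $\phi$ has type $1$ or $2$, then it is supported on linearly independent tuples, so its generating series has no terms with $T$ singular.

\begin{lemma}\label{lem:separation}
For each $w\mid p$, the adic space of $X_{L,E_w}$ has a quasi-compact open subset $\mathcal U$ that contains every cycle of type $2$ and meets no cycle of type $1$.
\end{lemma}

\begin{proof}
Extend scalars from $E_w$ to $\C_p$. Then $X_L$ is a union of components of the PEL moduli space of \cite[\S3]{RSZ}.
It carries an abelian scheme $A$ and a constant CM abelian variety $A_0$, both with an action of $E$ up to isogeny, and the tower of all levels at $p$ trivializes
\[
\Hom_{E_p}(V_pA_0,V_pA)\cong V_p .
\]
At a point of the tower above a cycle of type $i$, there is a tuple $y\in C_i$ whose components are induced by quasi-homomorphisms $A_0\to A$.

There is an embedding $\jmath:E\to\C_p$ for which $\Lie(A_0)_\jmath$ has rank $1$ and $\Lie(A)_\jmath$ has rank $2r-1$.
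The Hodge-Tate filtration $\Lie(A)(1)\subset V_pA\otimes\C_p$ thus defines a hyperplane in $V\otimes_{E,\jmath}\C_p$.
This is the Hodge-Tate period map \cite[\S2]{CS}, an $L_p$-equivariant quasi-compact morphism from the perfectoid limit of the tower to the projective space of linear forms $\mu$ on $V\otimes_{E,\jmath}\C_p$.
The Hodge-Tate filtration is functorial, so $\mu$ vanishes on the components of $y$.

Let $|\mu(x^\pm)|$ be the largest absolute value of $\mu$ on the components of $x^\pm$.
By the definition of $C_1$ and $C_2$, we have $|\mu(x^+)|\le|p|\,|\mu(x^-)|$ above the cycles of type $1$, and
\[
|\mu(x^-)|\le|p|\,|\mu(x^+)|
\]
above the cycles of type $2$.
These inequalities define disjoint $L_p$-stable quasi-compact open subsets of projective space.
Let $\mathcal U$ be the image in $X_{L,E_w}$ of the preimage of the second one. It is quasi-compact and open. It meets no cycle of type $1$, because those cycles are defined over $E_w$.
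\end{proof}

Fix $v\mid p$. Let $E^1$ be the norm one torus of $E/F$, and let $\mathcal O^1_j$ be the group of elements of the maximal compact subgroup of $E^1(\A_f)$ that are congruent to $1$ modulo $p^j$ at $v$.
Let $E_j/E$ be the abelian extension whose Galois group is $E^1(F)\backslash E^1(\A_f)/\mathcal O^1_j$, viewed as a quotient of $\A_E^\times$ through $z\mapsto\overline z/z$. It is unramified away from $v$.

\begin{lemma}\label{lem:norm}
If $Z(x,h)$ has type $1$ or $2$ and $T(x)\in p^j\mathrm M_r(\co_p)$, then $Z(x,h)$ is the norm of a cycle defined over $E_j$ and supported on $Z(x,h)$.
\end{lemma}

\begin{proof}
Modulo $p^j$, the tuple $y=h_p^{-1}x$ spans a Lagrangian direct summand of the lattice spanned by $x^+$ and $x^-$.
An element of $L_p$ that fixes $y$ acts trivially on this summand, hence also on the quotient, which is its dual. So its determinant is $1$ modulo $p^j$.
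Therefore the determinant maps the Shimura variety of $\mathrm U(V_x)$ that defines $Z(x,h)$ to the zero dimensional Shimura variety of $E^1$ of level $\mathcal O^1_j$.
By the reciprocity law the latter is $\mathrm{Spec}(E_j)$. The former is thus a scheme over $E_j$, and its image in $X_{L,E_j}$ is the required cycle.
\end{proof}

\subsection{The height pairing}
\label{ss:height}

Let $\mathbb T$ be the spherical Hecke algebra of $\mathrm U(V)$ over $\Z_p$ at the split places outside a sufficiently large finite set.
By the unramified theta correspondence, $\mathbb T$ acts on unramified Schwartz functions through the Hecke algebra of $G$.
So there are characters $\theta_1,\theta_2:\mathbb T\to\C$ such that any $G(\A_f)$-invariant pairing of $\pi_i$ with $S(V_f^r)$ is multiplied by $\theta_i(t)$ when $\phi$ is replaced by $t\phi$, provided that both arguments are unramified at the places used in $\mathbb T$.
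We also have $Z_T(t\phi)=tZ_T(\phi)$.
As $\pi$ is tempered, $\theta_1$ and $\theta_2$ occur in the cohomology of $X_L$ only in degree $2r-1$. For these facts see \cite[\S\S4 and 6]{LL1}.

Use the notation of \S\ref{ss:frames} with $X=X_L$.
Let $\sW\subset\sH[1/p]$ be the sum of the localizations at $\ker\theta_1$ and $\ker\theta_2$, and let $\sH_0\subset\sH$ be its preimage.
Then $\sW$ is a direct summand, and it is self-dual under the Poincar\'e pairing.
Choose $t_0\in\mathbb T$ such that
\[
\theta_1(t_0)\theta_2(t_0)\ne0,\qquad t_0H^{2r}(X_L)=0,\qquad t_0\sH\subset\sH_0 .
\]
By Hypothesis \ref{hyp}(4), each irreducible subquotient of $\sW\otimes\overline\Q_p$ is, up to an automorphism of the coefficient field, a summand of $\rho$ or of its conjugate $\rho^c\cong\rho^\vee(1)$.
By \cite{Car1,Car2}, the representation $\rho$ is pure of weight $-1$ at every finite place. It is crystalline above $p$, with Hodge-Tate weights $1-r,\ldots,r$ at each embedding.

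\begin{lemma}\label{lem:W}
For each finite place $w$ there is an isotropic $G_{E_w}$-stable subspace $\sW_w^+\subset\sW$, equal to zero if $w\nmid p$, with the following property.
For every finite extension $K'/E_w$, the quotient $\sW_w^-=\sW/\sW_w^+$ has $H^0(K',\sW_w^-)=0$. Moreover $H^1(K',\sW_w^-)=0$ if $w\nmid p$, and $H^1_g(K',\sW_w^-)=0$ if $w\mid p$.
\end{lemma}

\begin{proof}
For $w\nmid p$, purity gives the vanishing of $H^0$, duality gives the vanishing of $H^2$, and the Euler characteristic is zero.

Suppose $w\mid p$. The crystalline Frobenius eigenvalues of $\rho(-r)$ are the Satake parameters of $\Pi_w$ multiplied by $q_w^{r-1/2}$, and $r$ of these parameters are those of $\tau_w$.
Apply weak admissibility to a Frobenius-stable submodule with the corresponding $r$ eigenvalues. Since the $r$ smallest jumps of the Hodge filtration are $0,\ldots,r-1$, we find that $q_w^{r^2/2}\omega_{\tau_w}(\varpi_w)$ is $p$-integral.
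The unit $\alpha$ is a product of positive powers of these numbers, so each of them is a unit.
Hence the submodule is weakly admissible and has exactly the $r$ smallest jumps.
Thus $\rho|_{G_{E_w}}$ is an extension of a representation with Hodge-Tate weights $\le0$ by one with weights $\ge1$. By duality the same holds for $\rho^c$.

The representation $\sW$ is de Rham. In its potentially semistable Dieudonn\'e module, the part of negative slope is a subobject, and its formation is exact.
By d\'evissage it is weakly admissible and complementary to $\mathrm{Fil}^0$.
Let $\sW^+_w$ be the corresponding subrepresentation. It has Hodge-Tate weights $\ge1$, so it is isotropic, and $\sW_w^-$ has weights $\le0$.
The Frobenius eigenvalues have weight $-1$, so $H^0(K',\sW_w^-)=0$, and the dimension formulas of \cite[\S3.8]{BK} give $H^1_g(K',\sW_w^-)=0$.
\end{proof}

Let $E'/E$ be a finite extension. Call a cycle of codimension $r$ on $X_{L,E'}$ \emph{projected} if it has the form $Z=t_0^2Z'$, where $Z'$ has coefficients in $\Z_p$.
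Such a cycle has a frame relative to $\sH_0$: choose a class with residue $t_0Z'$, and apply $t_0$ to it.
This \emph{global frame} is unique up to torsion, since $\sH[1/p]/\sW$ has no $G_{E'}$-invariants by the Weil conjectures.
Its boundary is the Abel-Jacobi class of $Z$ in $H^1(E',\sW)$. This class is de Rham above $p$, because the extension lies in the cohomology of an open variety.

By Lemma \ref{lem:W}, at each place of $E'$ above $w$ the global frame lifts uniquely to a rational frame relative to $\sW_w^+$. We call this the \emph{local frame}.
As $\sW_w^+$ is isotropic, Poincar\'e duality turns a frame into a coframe with the same support.
Thus two disjoint projected cycles on $X_L$ have local linking classes
\[
u_w(Z_1,Z_2)\in H^1(E_w,\Q_p(1)).
\]
For $w\nmid p$, the valuation $\ord_wu_w(Z_1,Z_2)$ is Beilinson's local index \cite[Appendix A]{DL}. We fix the sign in Poincar\'e duality so that this holds. Define
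\begin{equation}\label{height}
\langle Z_1,Z_2\rangle_\lambda=-\Vol(L)\sum_{w\nmid\infty}\lambda\big(\Nm_{E_w/F_v}u_w(Z_1,Z_2)\big),
\end{equation}
where $\Vol(L)$ is the normalized volume of \cite[Definition 3.8]{LL1}.

Up to the factor $\pm\Vol(L)$, this is the local decomposition of Nekov\'a\v r's height \cite[\S\S4 and 6]{Nek}, for the splittings of the Hodge filtration given by the subspaces $\sW_w^+$.
In particular, it depends only on the Abel-Jacobi classes, which lie in $H^1_f(E,\sW)$.
It is compatible with change of level and invariant under $\mathrm U(V)(\A_f)$.
We extend it $\C_p$-bilinearly. It then applies to $\Theta(\xi_i,\phi)$, since $t_0$ acts on this class by the nonzero scalar $\theta_i(t_0)$.

\subsection{Places that do not contribute}

\begin{proposition}\label{prop:decay}
For $i=1,2$, let $\phi_i$ be the image under $t_0^2$ of an $L$-fixed Schwartz function of type $i$, let $T_i>0$, and set $Z_i^{(N)}=Z_{p^{2N}T_i}(\phi_i)$.
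If $w$ lies above $p$, or is split over $F$, then
\[
\lim_{N\to\infty}\lambda\big(\Nm_{E_w/F_v}u_w(Z_1^{(N)},Z_2^{(N)})\big)=0 .
\]
\end{proposition}

\begin{proof}
By linearity we may assume that the Schwartz functions take values in $\Z_p$.
By Lemma \ref{lem:norm}, for any $j$ and all large $N$, the cycle $Z_i^{(N)}$ is the norm of a projected cycle $Z_i'$ over $E_j$ that is supported on cycles of type $i$.

Suppose first that $w\mid p$, and form the fields $E_j$ using the place $v$ below $w$. Set $K=E_w$.
The Galois group of $\bigcup E_j$ over $E$ is the product of a finite group and a finitely generated $\Z_p$-module, and its inertia group at $w$ is infinite.
So the union of the completions of the $E_j$ contains a ramified $\Z_p$-extension $K_\infty=\bigcup K_k$ of $K$.

We claim that $H^0(K_\infty,\sW_w^-)=0$.
If not, some character of $\Gal(K_\infty/K)$ is crystalline with a Frobenius eigenvalue of weight $-1$. On $K^\times$ it has the form
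\[
y\mapsto\beta^{\ord_w(y)}\prod_{\jmath:K\to\overline\Q_p}\jmath(y)^{n_\jmath},
\]
with $n_\jmath\in\Z$ and with $\beta$ a Weil number of nonzero weight.
If $v$ is nonsplit, the character is trivial on $F_v^\times$. Evaluating it on $\Z_p^\times$ shows that $\sum n_\jmath=0$, and evaluating it at $p$ then shows that $\beta$ is a root of unity.
If $v$ is split, choose $y\in E^1(F)$ whose divisor is a nonzero multiple of $w-\overline w$. The character is trivial on $y$, and all conjugates of $y$ have complex absolute value $1$.
In both cases $\beta$ has weight zero, a contradiction.

Let $\sH^+\subset\sH$ be the preimage of $\sW_w^+$, so that $\sH^-=\sH_0/\sH^+$ is a lattice in $\sW_w^-$.
By the claim, $H^0(K_\infty,\sW_w^-/\sH^-)$ is finite. Let $p^c$ be its exponent. Then $p^c$ kills the torsion of $H^1(K_k,\sH^-)$ for every $k$.

Given $k$, choose $j$ so that the completions of $E_j$ above $w$ contain $K_k$.
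Take the norms of the global frame of $Z_i'$ from these completions to $K_k$, and add them.
We obtain a frame over $K_k$, relative to $\sH_0$, whose norm to $K$ is the global frame of $Z_i^{(N)}$.
The obstruction to lifting it to a frame relative to $\sH^+$ lies in $H^1(K_k,\sH^-)$, and is torsion by Lemma \ref{lem:W}.
So $p^c$ times this frame lifts. By uniqueness, the norm of the lift is $p^c$ times the local frame of $Z_i^{(N)}$. We conclude that
\[
p^{2c}\,u_w(Z_1^{(N)},Z_2^{(N)})=u(\Nm_{K_k/K}e,\Nm_{K_k/K}\ell)
\]
for an integral frame $e$ supported on cycles of type $1$ and an integral coframe $\ell$ supported on cycles of type $2$.
We may let $k$ tend to infinity with $N$. Lemma \ref{lem:separation} and Theorem \ref{Thm C} now prove the proposition for $w$.

Next suppose that $w\nmid p$ is split, and form the fields $E_j$ using any place above $p$. They are unramified at $w$.
A power of the Frobenius at $w$ is represented, at the chosen $p$-adic place, by an element of $E^1(F)$ that is not a root of unity. So the Frobenius has infinite order in $\Gal(\bigcup E_j/E)$, and the residue degree $d_j$ of $w$ in $E_j$ tends to zero $p$-adically.
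By \eqref{projection},
\[
\ord_wu_w(Z_1^{(N)},Z_2^{(N)})=d_j\sum_{w'\mid w}\ord_{w'}u_{w'}(Z_1',Z_2^{(N)}).
\]
It remains to bound the denominators of the terms on the right.

Each term is determined by the restriction of $u_{w'}$ to the inertia group $I$ at $w$.
The local frame of $Z_2^{(N)}$ defines a Galois equivariant functional on the whole of $H^{2r-1}(X_L,S_2)[1/p]$, where $S_2$ is the support.
Therefore $u_{w'}|_I$ does not change if the local frame of $Z_1'$ is replaced by any other $I$-fixed class with the same residue.
Such a class can be chosen with denominator dividing the exponent of the torsion in the finitely generated module $H^1(I,\sH_0)$.
With this choice, the coframe enters only through the trace map of $Z_2^{(N)}$, which is integral. This gives the required bound.
\end{proof}

\section{$p$-adic arithmetic Siegel-Weil}
\label{s:ASW}

We now combine Proposition \ref{prop:decay} with the known local formulas away from $p$.

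\subsection{Places prime to $p$}

For each nonsplit $v\nmid p$, let $\Lambda_v\subset V_v$ be the lattice used in \cite{LL2}. It is self-dual for the pairing defined by $\psi_E$ if $v\notin S$, and almost self-dual if $v\in S$.
From now on $L=\prod L_v$, where $L_v$ is the stabilizer of $\Lambda_v$ at these places.
Call a pair $(\phi_1^0,\phi_2^0)$ of $L$-fixed Schwartz functions \emph{admissible} if $\phi_i^0$ has type $i$ and has component $\one_{\Lambda_v^r}$ at every nonsplit $v\nmid p$.

Let $(\phi_1,\phi_2)$ be admissible, and set $\Phi=\phi_1\otimes\phi_2$. Apply \S\ref{ss:measure} to the standard sections through $f_\Phi$, with $\Sigma$ large enough.
For a finite place $v\nmid p$ and a split cusp $g$, define, in the notation of \eqref{coefficient},
\[
D_v(T_1,T_2,g)=c_\infty c_p\sum_T\frac{dW_{T,v}}{dX}(1)\prod_{v'\nmid pv\infty}W_{T,v'}(1).
\]
This is extended by linearity if $\Phi$ is not a pure tensor.
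For $v\in S$, let $\mathcal R_v=\Eis(f)$, where $f$ is obtained from $f_\Phi$ by replacing its component at $v$ with the normalized spherical section.

\begin{lemma}\label{lem:derivative}
We have $\mathcal E_1=0$, and for every split cusp $g$,
\[
a_{T_1,T_2}(\partial_\lambda\mathcal E,g)=\sum_{v\nmid p\ \mathrm{nonsplit}}\lambda(\varpi_v)\,D_v(T_1,T_2,g).
\]
\end{lemma}

\begin{proof}
The Hermitian space defined by a matrix $T>0$ differs from $V$ in the sign of its discriminant at exactly one archimedean place.
So it also differs from $V$ at some finite place $v$, which must be nonsplit. If $T\in\Omega$, then $v\nmid p$ by Lemma \ref{lem:density}.
As $V_v$ does not represent $T$, we have $W_{T,v}(1)=0$.
Both claims now follow from \eqref{coefficient} and the Leibniz rule.
\end{proof}

The next result is quoted from the literature. It is the semi-global form of the arithmetic Siegel-Weil formulas of \cite{LZ} and \cite{LL2}.

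\begin{proposition}[Li-Zhang, Li-Liu]\label{prop:away}
There are an element $t_1\in\mathbb T$ with $\theta_1(t_1)\theta_2(t_1)\ne0$, and constants $c_v$ for $v\in S$, with the following property.
Set $t=t_0^2t_1$, let $(\phi_1^0,\phi_2^0)$ be admissible, let $\phi_i=t\phi_i^0$, and let $g=(g_1,g_2)$ be a split cusp. For $T_1,T_2>0$ and $w\nmid p$, set
\[
i_w=\ord_wu_w\big(Z_{T_1}(\omega(g_1)\phi_1),Z_{T_2}(\omega(g_2)\phi_2)\big).
\]
\begin{enumerate}
\item
We have $i_w=0$ for all split $w$ outside a finite set that does not depend on $T_1$ and $T_2$.
\item
If $w$ lies above a nonsplit place $v$, then
\[
-\Vol(L)\,\frac{\log q_w}{\log q_v}\,i_w=D_v(T_1,T_2,g)+c_v\,a_{T_1,T_2}(\mathcal R_v,g),
\]
where the last term is omitted if $v\notin S$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), see \cite[\S7]{LL1}. Outside a finite set the integral model is smooth, and the closures of the two cycles are disjoint. Indeed, at a common point $A$ would be isogenous to $A_0^{2r}$, which the signature forbids at a split place.

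For (2), see \cite[Propositions 8.1 and 9.1]{LL1} and their extensions in \cite[\S4]{LL2}. These are stated using the derivative in $s$, where $X=q_v^{-s}$.
We explain why they apply to our data.
The proofs take place on an integral model localized at the residue characteristic of $v$. The level and the Schwartz functions at other residue characteristics enter only through orbital integrals, so the splitting type of $p$ plays no role.
The condition of regular support, imposed there at auxiliary split places, ensures that only nonsingular $T$ occur. Here this is ensured by $C_1\times C_2$.
Finally, the comparison of Beilinson's index with the intersection number is valid for any coefficient prime other than the residue characteristic of $v$. It is for this comparison at $v\in S$ that $t_1$ is needed. The results are used in the same way, with coefficient prime $p$, in \cite[Proposition 4.33]{DL}.
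\end{proof}

\subsection{The formula}

Let $\phi_i=t\phi_i^0$ be as in Proposition \ref{prop:away}. The forms $\mathcal R_v$ have bounded coefficients by Lemma \ref{lem:coefficients}. So, for a small enough level $\mathcal K^p$, we may define a holomorphic form
\[
\mathcal D_\lambda=\bU^\infty\Big(\partial_\lambda\mathcal E+\sum_{v\in S}c_v\lambda(\varpi_v)\,\mathcal R_v\Big)\in\mathcal M .
\]

\begin{theorem}[$p$-adic arithmetic Siegel-Weil]\label{thm:ASW}
For every split cusp $g$, and all $T_1,T_2>0$ that lie in $\fh$,
\[
\lim_{N\to\infty}\big\langle Z_{p^{2\cdot N!}T_1}(\omega(g_1)\phi_1),\,Z_{p^{2\cdot N!}T_2}(\omega(g_2)\phi_2)\big\rangle_\lambda=a_{T_1,T_2}(\mathcal D_\lambda,g).
\]
\end{theorem}

\begin{proof}
The two cycles are disjoint by Lemma \ref{lem:separation}, so \eqref{height} applies.
By Proposition \ref{prop:away}(2) and Lemma \ref{lem:derivative}, the nonsplit places prime to $p$ together contribute the coefficient of
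\[
\partial_\lambda\mathcal E+\sum_{v\in S}c_v\lambda(\varpi_v)\,\mathcal R_v
\]
at $g$ with index $(p^{2\cdot N!}T_1,p^{2\cdot N!}T_2)$. By \eqref{U coefficients}, this tends to $a_{T_1,T_2}(\mathcal D_\lambda,g)$.
By Proposition \ref{prop:away}(1), the other nonzero terms come from a finite set of places independent of $N$. Each of them tends to zero by Proposition \ref{prop:decay}.
\end{proof}

\subsection{Proof of the main theorems}

Choose pure tensors $\xi$, $\phi_1^0$, $\phi_2^0$, with $\xi_p$ as in Proposition \ref{prop:zeta p} and with $(\phi_1^0,\phi_2^0)$ admissible for a small enough $L$, such that all local zeta integrals $\fZ_v$ with $v\nmid p$ are nonzero.
This is possible at split places because every section there has the form $f_{\Phi_v}$. At nonsplit places it is possible by Hypothesis \ref{hyp}(2) and the calculations of \cite[\S3]{LL1} and \cite[\S3]{LL2}.

Take $\mathbb T$ away from all places where these data ramify, set $\phi_i=t\phi_i^0$ and $\Phi=\phi_1\otimes\phi_2$, and enlarge $\Sigma$ to contain the places involved in $t$. As $\theta_1(t)\theta_2(t)\neq0$, we have
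\begin{equation}\label{nonzero}
\fZ_\Sigma^p(\xi,f_\Phi)\ne0 .
\end{equation}

\begin{lemma}\label{lem:pairing}
The measure $\Lp^\Sigma$ has total mass zero, and
\[
(\xi,\mathcal D_\lambda)=c_\xi\cdot\partial_\lambda\Lp^\Sigma\cdot\frac{\fZ_\Sigma^p(\xi,f_\Phi)}{b^\Sigma(1)} .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{master}, \eqref{nonzero} and the vanishing of $\mathcal E_1$.
The function $\chi\mapsto\fZ^p_\Sigma(\xi,f_\chi)$ is rational in the values $\chi(\varpi_v)$, with a denominator that does not vanish at $\chi=1$.
After clearing this denominator, \eqref{master} becomes an equality of bounded measures. The Leibniz rule then shows that $(\xi,\bU^\infty\partial_\lambda\mathcal E)$ is the right-hand side of the stated formula.
For $v\in S$, the form $\bU^\infty\mathcal R_v$ is spherical at $v$, while $\pi_v$ is not. So it pairs to zero with $\xi$.
\end{proof}

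Adding a place $v$ to $\Sigma$ multiplies $\Lp^\Sigma$ by the measure $\chi\mapsto L(1/2,\Pi_v\otimes\chi_E)^{-1}$, which is nonzero at $\chi=1$ by temperedness.
Hence the total mass is zero for every $\Sigma$.
It also follows that the right-hand side of Theorem \ref{Thm A}, and the hypothesis of Theorem \ref{Thm B}, do not depend on $\Sigma$.

\begin{proof}[Proof of Theorem \ref{Thm B}]
By Lemma \ref{lem:pairing} and \eqref{nonzero}, we have $\mathcal D_\lambda\neq0$. So it has a nonzero coefficient at some split cusp, and the indices of this coefficient are positive definite and lie in $\fh$.
By Theorem \ref{thm:ASW}, some pair of projected special cycles has nonzero height. Their Abel-Jacobi classes in $H^1_f(E,\sW)$ are therefore nonzero.

By purity, no subquotient of the $G_E$-module $\sW\otimes\overline\Q_p$ has invariants under a decomposition group at a finite place. So $H^1_f(E,-)$ is left exact on these subquotients.
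Thus $H^1_f$ is nonzero for some irreducible subquotient, and hence for $\rho$ or $\rho^c$. These two representations have isomorphic Selmer groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm A}]
Both sides of the desired equality are linear functionals on $\pi_1\otimes\pi_2\otimes S(V_f^{2r})$ that are invariant under $G(\A_f)\times G(\A_f)\times\mathrm U(V)(\A_f)$.
By a theorem of Rallis, the map $\Phi_v\mapsto f_{\Phi_v}$ identifies the coinvariants of $S(V_v^{2r})$ under $\mathrm U(V_v)$ with a direct summand of $I_v(1)$.
As $\pi_v$ is tempered, the space of invariant functionals on $\pi_{1,v}\otimes\pi_{2,v}\otimes I_v(1)$ is spanned by $\fZ_v$; see \cite[Proposition 3.6]{LL1}.
So it suffices to check the equality on a single vector with nonzero zeta integral.
Let $h$ be the constant such that the left-hand side equals $h\cdot\fZ_\Sigma$ on data unramified outside $\Sigma$.

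Return to the data chosen above. Let $\mathcal H$ be the height pairing of the generating series of $\phi_1$ with that of $\phi_2$, so that
\[
a_{T_1,T_2}(\mathcal H,g)=\big\langle Z_{T_1}(\omega(g_1)\phi_1),Z_{T_2}(\omega(g_2)\phi_2)\big\rangle_\lambda .
\]
By \cite{Rau}, this is a holomorphic form, and we may assume that it has level $\mathcal K\times\mathcal K$.
Theorem \ref{thm:ASW} and \eqref{U coefficients} show that the coefficients of $\bU^{N!}\mathcal H$ at split cusps converge to those of $\mathcal D_\lambda$.
These coefficients span the dual of the finite dimensional space of forms of level $\mathcal K\times\mathcal K$. Hence
\[
\lim_{N\to\infty}(\xi,\bU^{N!}\mathcal H)=(\xi,\mathcal D_\lambda).
\]

On the other hand, $(\xi,\bU^N\mathcal H)$ is the left-hand side of Theorem \ref{Thm A} for the Schwartz function $\bU^N\Phi$. By Proposition \ref{prop:zeta p}, for large $N$ it equals
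\[
h\cdot c_\xi\,\alpha^{2N}\,\gamma(1/2,\tau,\psi_E)^{-1}\,\fZ^p_\Sigma(\xi,f_\Phi).
\]
Comparing the limit with Lemma \ref{lem:pairing}, and using \eqref{nonzero}, we find
\[
h=\gamma(1/2,\tau,\psi_E)\cdot\frac{\partial_\lambda\Lp^\Sigma}{b^\Sigma(1)} .\qedhere
\]
\end{proof}

\end{document}
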